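\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\var}{var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
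\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Holomorphic open books and normal almost contact five-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every almost contact structure on a closed simply connected
five-manifold is homotopic to a normal one. First, we construct automorphisms of
rational surfaces whose action on homology encodes a prescribed torsion group. We
then close up their suspensions with an invariant divisor and adjust the result by
holomorphic surgeries. As a consequence, Yau's problem on the existence of complex
structures has a positive answer for the product of a closed simply connected
five-manifold with a circle, with an odd-dimensional sphere, or with another such
five-manifold.
\end{abstract}

\maketitle

\section{Introduction}

This paper solves the existence problem for normal almost contact structures on
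closed simply connected manifolds of dimension five.

Yau asked whether every closed almost complex manifold of real dimension at least
six admits a complex structure \cite[Problem 52]{Yau}. After the recent construction
of complex structures on $S^6$ \cite{AC,Engel}, positive answers were obtained for
$S^2\times S^4$ \cite{GFL,LLZ}, for $T^2\times S^4$ \cite{GTY1} and for further
products with $S^4$ \cite{GTY2}. The problem has a counterpart in odd dimensions. An
almost contact structure on a manifold $V$ defines a translation invariant almost
complex structure on $V\times\R$, and following Sasaki and Hatakeyama \cite{SH} it is
called \emph{normal} if the latter is integrable. Morimoto proved that the product of
two normal almost contact manifolds is complex \cite{Morimoto}, the first examples
being the manifolds of Hopf and of Calabi--Eckmann. One is therefore led to ask:

\medskip
\noindent\textbf{Question:} which almost contact structures are homotopic to normal ones?
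\medskip

In dimension three normality is very restrictive, since only Seifert manifolds can
occur \cite{Geiges97}. On closed simply connected five-manifolds the analogous
question for contact structures has a positive answer \cite{Geiges91}, but much less
was known about normal ones. The usual sources of examples are Sasakian manifolds and
Seifert circle bundles over complex orbifolds (see \cite{BG,Manjarin}). All of these
carry circle actions without fixed points, and Koll\'ar showed that such an action
severely restricts the torsion of the second homology group \cite{Kollar}. For
instance, it cannot exist on the simply connected five-manifold with
$H_2=(\Z/3)^2\oplus(\Z/9)^2$. To our knowledge, it was not known whether the product of
this manifold with a circle is complex.

We show that normality imposes no restriction at all: \emph{every almost contact
structure on a closed simply connected five-manifold $V$ is homotopic to a normal one}
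(Theorem \ref{thm:main}). It follows that every almost complex structure on
$V\times S^1$ is homotopic to a complex structure (Corollary \ref{cor:yau}).

Informally, we present $V$ as an open book whose page is a complex surface and whose
monodromy is holomorphic. The mapping torus of an automorphism $\varphi$ of a complex
surface is always normal, but its fundamental group is infinite. If $\varphi$ belongs
to a circle action near a contractible invariant curve, we can remove this curve and
use a logarithm of $\varphi$ to attach a binding
$$L\times D^2,$$
where $L$ is the link of the contracted curve. This kills the circle direction and
preserves normality. The homology of the resulting manifold is determined by the
action of $\varphi$ on homology, and rational surfaces turn out to have enough
automorphisms of positive entropy to produce every possible torsion group.

The automorphisms come from a construction of McMullen \cite{McMullen}, who also used
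transcendence theory to linearize them at fixed points. Linearization along a whole
invariant curve appears in the work of Bedford and Kim \cite{BK}, and a counterpart of
our Proposition \ref{prop:linear} for contracting automorphisms is due to Favre and
Ruggiero \cite{FR}. Our use of holomorphic $\C$-actions follows \cite{LN,Manjarin},
and the surgery along closed orbits is close in spirit to the equivariant surgeries
of Bosio and Meersseman \cite{BM}.

Here is the plan of the text. Section 2 collects what we need about normal
structures, five-manifolds and rational surfaces.

In Section 3 we construct the monodromy. Given a finite abelian group $A$, we find an
element $\gamma$ of the Weyl group of a blow-up of the plane whose variation has
cokernel
$$H(\gamma)\simeq A\oplus A.$$
We arrange that $\gamma$ is induced by an automorphism, and we linearize this
automorphism along an anticanonical curve.

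Section 4 deals with the filling procedure. Applied to the automorphisms of Section 3,
it produces the rational homology spheres. Applied to closed orbits, it raises the
second Betti number and lets us prescribe the first Chern class. The main theorem
then follows from the Smale--Barden classification.

\section{Preliminaries}

\subsection*{Conventions}
Homology and cohomology have integer coefficients, and $D^2\subseteq\C$ is the closed
unit disc. We write $M^*=\Hom(M,\Z)$ for a free abelian group $M$ of finite rank. A
nonzero element of $M$ has \emph{divisibility} $d\geq1$ if it is $d$ times a primitive
element, and the zero element has divisibility $0$.

\subsection{Normal almost contact structures}

\begin{definition}
An \emph{almost contact structure} on a manifold $V$ consists of a vector field
$\xi$, a $1$-form $\eta$ and an endomorphism $\Phi$ of $TV$ such that $\eta(\xi)=1$
and $\Phi^2=-\id+\eta\otimes\xi$. It is \emph{normal} if the almost complex structure
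$$J(v+f\partial_s)=\Phi v-f\xi+\eta(v)\partial_s$$
on $V\times\R$ is integrable. Its first Chern class $c_1\in H^2(V)$ is that of $J$.
\end{definition}

It will be easier to construct the complex manifold $V\times\R$ directly.

\begin{definition}
A \emph{complex cylinder} is a complex manifold $X$ with a holomorphic action of $\C$
and a smooth function $h:X\to\R$, called the \emph{height}, such that
$$h(u\cdot p)=h(p)+\Im u\qquad\text{for all }u\in\C,\ p\in X.$$
Its \emph{base} is the manifold $V=X/i\R\simeq h^{-1}(0)$.
\end{definition}

\begin{lemma}\label{lem:cylinder}
The base of a complex cylinder $X$ has a normal almost contact structure, whose first
Chern class is $c_1(X)$.
\end{lemma}

\begin{proof}
The map $(p,s)\mapsto(is)\cdot p$ is a diffeomorphism $h^{-1}(0)\times\R\to X$, under
which the complex structure $J$ of $X$ is translation invariant. The generator $\xi$
of the action of $\R\subseteq\C$ is translation invariant, is tangent to $h^{-1}(0)$
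and satisfies $J\xi=\partial_s$. For $v\in TV$ define $\Phi$ and $\eta$ by
$Jv=\Phi v+\eta(v)\partial_s$. Then $\eta(\xi)=1$, and $J^2=-\id$ gives
$\Phi^2=-\id+\eta\otimes\xi$.
\end{proof}

Given a real number $c\neq0$, we may replace the action by $(u,p)\mapsto(cu)\cdot p$
and the height by $h/c$. We call this \emph{rescaling} by $c$. It changes neither the
complex manifold $X$ nor its base.

\begin{example}\label{ex:sphere}
The manifold $\C^{k+1}\setminus\{0\}$, with $u\cdot z=e^{-iu}z$ and $h=\log|z|$, is a
complex cylinder with base $S^{2k+1}$.
\end{example}

\begin{example}\label{ex:suspension}
The \emph{suspension} of an automorphism $\varphi$ of a complex manifold $S$ is
$$(S\times\C)\big/\,(x,u)\sim(\varphi(x),u+1),$$
with $\C$ acting by translation on $u$ and with height $\Im u$. Its base is the
mapping torus of $\varphi$.
\end{example}

\begin{example}[\cite{Morimoto}]\label{ex:product}
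Let $X$ and $X'$ be complex cylinders with bases $V$ and $V'$, and let $u\in\C$ act on
$X\times X'$ by $(p,p')\mapsto(u\cdot p,(iu)\cdot p')$. This adds $(\Im u,\Re u)$ to
the pair of heights, so the action is free and proper and $V\times V'$ is a global
slice. Hence $V\times V'$ is a complex manifold.
\end{example}

\subsection{Simply connected five-manifolds}
Almost contact structures on an oriented five-manifold, as well as almost complex
structures on an oriented six-manifold, are up to homotopy the sections of a bundle
with fiber
$$SO(5)/U(2)\simeq SO(6)/U(3)\simeq\C\P^3.$$
The only nonzero homotopy group of this space in degrees at most six is $\pi_2=\Z$.
Thus two structures are homotopic if and only if their difference class in $H^2$
vanishes, and twice this class is, up to sign, the difference of their first Chern
classes (see \cite{Geiges91,Wall}). In particular, if $H^2$ is torsion-free then the
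homotopy class is determined by the orientation and $c_1$.

\begin{proposition}\label{prop:barden}
Let $V$ and $V'$ be closed simply connected five-manifolds with almost contact
structures $\sigma$ and $\sigma'$.
\begin{enumerate}
\item The torsion subgroup of $H_2(V)$ is isomorphic to $A\oplus A$ for some finite
abelian group $A$.
\item If $H_2(V)\simeq H_2(V')$ and the classes $c_1(\sigma)$ and $c_1(\sigma')$ have
the same divisibility, then there is a diffeomorphism $f:V\to V'$ such that
$f^*\sigma'$ is homotopic to $\sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
We orient both manifolds by their structures and use two facts from \cite{Barden}.
First, the linking form $b$ on the torsion of $H_2(V)$ is nonsingular and
skew-symmetric, and $b(x,x)=0$ if and only if $w_2(V)$ vanishes on $x$. Second, every
isomorphism $H_2(V)\to H_2(V')$ preserving the linking forms and $w_2$ is induced by
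an orientation preserving diffeomorphism.

Since $w_2(V)$ is the reduction of $c_1(\sigma)\in H^2(V)=\Hom(H_2(V),\Z)$, it vanishes
on torsion classes. So $b$ is alternating. A finite abelian group with a nonsingular
alternating form is isomorphic to $A\oplus\Hom(A,\Q/\Z)$ with its standard form, which
proves (1) and shows that the group determines the form. In the situation of (2) we
can therefore find an isomorphism $H_2(V)\to H_2(V')$ preserving both $b$ and $c_1$,
hence also $w_2$. If $f$ realizes it, then $f^*\sigma'$ and $\sigma$ have the same
orientation and the same first Chern class.
\end{proof}

\subsection{Weyl groups and rational surfaces}
Let $n\geq10$ and let $I_n$ be the lattice with orthogonal basis $e_0,\dots,e_n$, where
$e_0^2=1$ and $e_i^2=-1$ for $i\geq1$. It is the second homology of a blow-up of
$\P^2$ at $n$ points, whose anticanonical class is $\kappa=3e_0-e_1-\dots-e_n$. We have
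$\kappa^2=9-n<0$. The sublattice $\Lambda_n=\kappa^\perp$ has signature $(1,n-1)$ and
basis
$$a_0=e_0-e_1-e_2-e_3,\qquad a_i=e_i-e_{i+1}\quad(1\leq i\leq n-1).$$
A vector $a$ with $a^2=-2$ defines the reflection $s_a(x)=x+(x\cdot a)a$.

\begin{definition}
The \emph{Weyl group} $W_n$ is generated by the reflections in $a_0,\dots,a_{n-1}$. A
\emph{root} is the image of some $a_i$ under an element of $W_n$.
\end{definition}

The group $W_n$ fixes $\kappa$ and contains the permutations of $e_1,\dots,e_n$ and the
reflections in all roots. It is an irreducible Coxeter group whose Tits form is
nondegenerate and indefinite, so it is Zariski dense in the orthogonal group of
$\Lambda_n\otimes\C$ by \cite{BH}. For $m<n$ we regard $\Lambda_m\subseteq\Lambda_n$ and
$W_m\subseteq W_n$ in the obvious way.

\begin{theorem}[{\cite[Sections 5--7]{McMullen}}]\label{thm:mcmullen}
Let $\gamma\in W_n$ and let $v\in\Lambda_n\otimes\C$ be an eigenvector of $\gamma$ with
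eigenvalue $\mu\neq1$ which is orthogonal to no root. Then there is a blow-up $S$ of
$\P^2$ at $n$ distinct smooth points of a cuspidal cubic, with an automorphism
$\varphi$ acting as $\gamma$ on $H_2(S)=I_n$. It preserves the strict transform $C$ of
the cubic, and its differential at the cusp has eigenvalues $\mu^2$ and $\mu^3$.
\end{theorem}

\begin{proof}
We include the argument, since we need this precise form of the statement.
Parametrize the smooth points of the cubic $yz^2=x^3$ by $[t:t^3:1]$. The degree and the
sum of the parameters identify its Picard group with $\Z\oplus\C$, and $\OO(1)$
corresponds to $(3,0)$. The numbers $t_i=v\cdot e_i-(v\cdot e_0)/3$ are distinct
because $e_i-e_j$ is a root. Let $\pi:S\to\P^2$ be the blow-up of the corresponding
points, with exceptional curves $E_i$. The restriction $\Pic(S)\to\Pic(C)$ has the form
$x\mapsto(x\cdot\kappa,\rho(x))$, with $\rho(x)=v\cdot x$ for $x\in\Lambda_n$. In
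particular no root restricts trivially to $C$.

We claim that for every $g\in W_n$ the classes $ge_1,\dots,ge_n$ are those of disjoint
$(-1)$-curves, contracted by a morphism $S\to\P^2$ under which lines pull back to
$ge_0$. Each of these curves meets the anticanonical curve $C$ once, so such a morphism
embeds $C$ as a cubic. It suffices to pass from $g$ to $gs_{a_i}$, and only $i=0$ needs
an argument. No three of the $n$ points of $\P^2$ determined by $g$ are collinear, for
otherwise a root $g(e_0-e_i-e_j-e_k)$ would restrict trivially to $C$. The quadratic
transformation centered at the first three points then gives the claim.

Let $\pi'$ and $E_i'$ be the morphism and the curves obtained for $g=\gamma$. The
functional $\rho\circ\gamma-\mu^{-1}\rho$ vanishes on $\Lambda_n$, so it equals
$x\mapsto b\,(x\cdot\kappa)$ for some $b\in\C$. Hence the automorphism
$f(t)=\mu^{-1}t+b$ of $C$ satisfies $f_*(x|_C)=(\gamma x)|_C$ for all $x\in I_n$. Taking
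$x=e_0$, we may assume after a projective change of coordinates that $\pi'\circ f=\pi$
on $C$. Taking $x=e_i$, we get $\pi'(E_i')=\pi(E_i)$. Thus
$\varphi=(\pi')^{-1}\circ\pi$ is an automorphism that induces $\gamma$ and restricts to
$f$. Finally, if $t_0$ is the finite fixed point of $f$, then $f$ multiplies
$s=1/(t-t_0)$ by $\mu$, and $s^2,s^3$ give a basis of the cotangent space of $S$ at the
cusp.
\end{proof}

\section{Automorphisms with prescribed variation}

\subsection{The variation group}

\begin{definition}
The \emph{variation group} of $\gamma\in W_n$ is
$$H(\gamma)=\Lambda_n/(\gamma-1)I_n.$$
We say that $\gamma$ is \emph{supported} on a subgroup $M\subseteq\Lambda_n$, with
\emph{variation} $B:M^*\to M$, if $\gamma x=x+B(x|_M)$ for all $x\in I_n$. Here
$x|_M\in M^*$ denotes the pairing with $x$.
\end{definition}

Since $I_n$ is unimodular and $\Lambda_n$ is primitive, the map $I_n\to\Lambda_n^*$ is
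surjective.

\begin{example}\label{ex:reflection}
The reflection in a root $a$ is supported on $\Z a$, and its variation is an
isomorphism. An element $\gamma\in W_m\subseteq W_n$ fixes every vector orthogonal to
$\Lambda_m$. It is therefore supported on $\Lambda_m$, and the cokernel of its variation
is the group $H(\gamma)$ computed in $W_m$.
\end{example}

\begin{example}\label{ex:transvection}
Consider the vectors
$$a=e_1-e_{n+1},\qquad\delta=3e_0-e_1-\dots-e_7-e_{n+1}-e_{n+2}$$
of $\Lambda_{n+2}$, and let $M=\Z a\oplus\Z\delta$. We have $\delta^2=a\cdot\delta=0$.
Looking at the coefficients of $e_{n+1}$ and $e_{n+2}$, we see that
$\Lambda_{n+2}=\Lambda_n\oplus M$ as groups. Both $a$ and $\delta-a$ are roots: up to
permutations, $s_{a_0}$ takes $3e_0-2e_1-e_2-\dots-e_8$ to $2e_0-e_1-\dots-e_6$, and the
latter to $a_0$. So $\tau=s_as_{\delta-a}$ lies in $W_{n+2}$, and by induction on
$m\geq1$,
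$$\tau^mx=x+m(x\cdot\delta)\,a+\big(m^2(x\cdot\delta)-m(x\cdot a)\big)\delta.$$
Hence $\tau^m$ is supported on $M$. Its variation has image $mM$ and cokernel
$(\Z/m)^2$.
\end{example}

The next lemma is the homological version of the familiar fact that plumbing the pages
of open books produces a connected sum.

\begin{lemma}\label{lem:sum}
Suppose that $\Lambda_n=M_1\oplus\dots\oplus M_k$, the sum not being necessarily
orthogonal, and that $\gamma_j\in W_n$ is supported on $M_j$ with variation $B_j$. Then
$$H(\gamma_1\cdots\gamma_k)\simeq\coker B_1\oplus\dots\oplus\coker B_k.$$
\end{lemma}

\begin{proof}
For $x\in I_n$ put $p_j=(\gamma_{j+1}\cdots\gamma_kx)|_{M_j}$. Then
$$(\gamma_1\cdots\gamma_k-1)x=\sum_jB_jp_j
\qquad\text{and}\qquad
p_j=x|_{M_j}+\sum_{i>j}(B_ip_i)|_{M_j}.$$
The tuple $(x|_{M_j})_j$ takes every value in $\bigoplus M_j^*=\Lambda_n^*$. The second
formula is a unitriangular change of variables, so the same holds for $(p_j)_j$. Thus
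the image of $\gamma_1\cdots\gamma_k-1$ is the direct sum of the images of the $B_j$.
\end{proof}

\begin{corollary}\label{cor:group}
For every finite abelian group $A$ there are an odd $n\geq11$ and $\gamma\in W_n$ with
$H(\gamma)\simeq A\oplus A$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:sum}, the element $s_{a_0}\cdots s_{a_{10}}\in W_{11}$ has trivial
variation group. By the same lemma and the two examples, passing from $\gamma\in W_n$ to
$\gamma\tau^m\in W_{n+2}$ adds a summand $(\Z/m)^2$. We do this once for each cyclic
factor of $A$.
\end{proof}

\subsection{Removing periodic roots}
To apply Theorem \ref{thm:mcmullen} we have to control the subspace
$\Per(\gamma)\subseteq\Lambda_n\otimes\Q$ of vectors fixed by some positive power of
$\gamma$. Throughout this subsection, the eigenvalues of an element of $W_n$ are taken
on $\Lambda_n\otimes\C$.

\begin{lemma}\label{lem:salem}
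Suppose that $H(\gamma)$ is finite. Then $\gamma$ is semisimple and $1$ is not an
eigenvalue. There are simple real eigenvalues $\lambda>1$ and $\lambda^{-1}$, with the
same minimal polynomial $P$, and all the other eigenvalues have modulus one. Moreover,
there is an orthogonal decomposition
$$\Lambda_n\otimes\Q=\ker P(\gamma)\oplus\Per(\gamma),$$
where $\ker P(\gamma)$ has dimension $\deg P$ and $\Per(\gamma)$ is negative definite.
\end{lemma}

\begin{proof}
As $\gamma$ fixes $\kappa$, the finiteness of $H(\gamma)$ means that $\gamma-1$ is
invertible on $\Lambda_n\otimes\Q$. Reflections in roots preserve each half of the cone
$\{x^2\geq0\}\subseteq\Lambda_n\otimes\R$, so by Brouwer's theorem $\gamma$ has a
positive eigenvalue, necessarily different from $1$. Its inverse is also an eigenvalue.
The two eigenvectors are isotropic, hence span a plane of signature $(1,1)$, and
$\gamma$ acts on the negative definite orthogonal complement semisimply and with
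eigenvalues of modulus one. The conjugates of the algebraic integer $\lambda^{-1}$
cannot all lie in the closed unit disc, so $\lambda$ is one of them. By Kronecker's
theorem the other irreducible factors of the characteristic polynomial are cyclotomic,
and the decomposition follows.
\end{proof}

\begin{proposition}\label{prop:weyl}
For every finite abelian group $A$ there is an element of some Weyl group $W_n$,
$n\geq10$, which has variation group $A\oplus A$ and has an eigenvector orthogonal to
no root, whose eigenvalue $\mu$ has modulus one and is not a root of unity.
\end{proposition}

\begin{proof}
Take $n$ and $\gamma\in W_n$ as in Corollary \ref{cor:group}. The eigenvalues of $\gamma$
are invariant under inversion, $1$ is not among them and $n$ is odd, so $-1$ is an
eigenvalue. For $e$ in the orbit $W_ne_1$, the vector $a=e-e_{n+1}$ is a root and
$\Lambda_{n+1}=\Lambda_n\oplus\Z a$. By Lemma \ref{lem:sum}, the element
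$$\gamma'=\gamma s_a\in W_{n+1}$$
satisfies $H(\gamma')\simeq A\oplus A$. We will show that a general choice of $e$ works.

Write $a=y+a''$, where $y\in\Lambda_n\otimes\Q$ and $a''$ is orthogonal to $\Lambda_n$.
The vector $a''$ does not depend on $e$, while $y$ runs over a $W_n$-orbit in the quadric
$$Q=\big\{y\in\Lambda_n\otimes\C:\ y^2=-1+\tfrac1{n-9}\big\}.$$
The constant on the right is nonzero because $n\geq11$. Thus $Q$ is irreducible,
homogeneous under the orthogonal group and contained in no hyperplane, and our orbit is
Zariski dense in it. We can therefore choose $e$ so that $y$ avoids any given finite
collection of proper subvarieties of $Q$.

Let $\zeta$ be a root of unity which is an eigenvalue of $\gamma'$, with eigenvector
$x$. Then $\zeta\neq1$ and $\zeta$ has degree at most $n+1$, so it belongs to a finite
set independent of $e$. In $I_{n+1}\otimes\C$ we have
\begin{equation}\label{eq:eigen}
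(\zeta-\gamma)x=(x\cdot a)\,\gamma a.
\end{equation}
We claim that if $x\cdot a\neq0$, then $y$ lies in a proper subvariety of $Q$ depending
only on $\zeta$.

Suppose first that $\zeta$ is an eigenvalue of $\gamma$. The image of $\zeta-\gamma$ is
orthogonal to the nonzero subspace $\ker(\gamma-\zeta^{-1})$ of $\Lambda_n\otimes\C$. By
\eqref{eq:eigen} so are $a$ and $y$, and this is a proper condition on $y$.

Suppose now that $\zeta$ is not an eigenvalue of $\gamma$, so that $\zeta^2\neq1$. Put
$T=(\zeta-\gamma)^{-1}\gamma$. Equation \eqref{eq:eigen} gives $a\cdot Ta=1$, that is,
$$y\cdot Ty=1-(a'')^2/(\zeta-1).$$
If this held on all of $Q$, then by homogeneity $y\cdot Ty$ would be proportional to
$y^2$, and $T+T^*$ would be a scalar on $\Lambda_n\otimes\C$. However, on an eigenvector
of $\gamma$ with eigenvalue $\nu$ this operator acts as
$$\frac{\nu}{\zeta-\nu}+\frac{\nu^{-1}}{\zeta-\nu^{-1}}
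=-1+\frac{\zeta^2-1}{\zeta^2+1-\zeta(\nu+\nu^{-1})},$$
which takes different values at $\nu=-1$ and at the eigenvalue $\nu=\lambda>1$. This
proves the claim.

Choose $e$ so that $y$ avoids these finitely many subvarieties, is not orthogonal to
$\Per(\gamma)\neq0$, and is not orthogonal to any of the finitely many vectors of square
$-2$ in the definite lattice $\Per(\gamma)\cap\Lambda_n$. Every $x$ as above then
satisfies $x\cdot a=0$, and so $\gamma x=\zeta x$ by \eqref{eq:eigen}. Since
$\zeta\neq1$, this forces $x\in\Lambda_n\otimes\C$. We conclude that
$$\Per(\gamma')\subseteq\Per(\gamma)\cap y^\perp.$$
In particular $\Per(\gamma')$ contains no root and has dimension at most $n-3$.

Let $P$ be the polynomial that Lemma \ref{lem:salem} associates with $\gamma'$. Its
degree is at least $4$, so it has a root $\mu$ of modulus one, and $\mu$ is not a root of
unity. Let $v$ be a corresponding eigenvector, defined over $\Q(\mu)$. A root orthogonal
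to $v$ would be orthogonal to all the Galois conjugates of $v$, which span
$\ker P(\gamma')\otimes\C$. It would then lie in $\Per(\gamma')$, which is impossible.
\end{proof}

\subsection{Linearization along the anticanonical curve}
Let $(S,C,\varphi)$ be as in Theorem \ref{thm:mcmullen}. Since $C$ is irreducible and
$C^2<0$, it can be contracted to a point $o$ of a normal complex surface $Z$
\cite{Grauert}, and $\varphi$ descends to $Z$. We will need the following result.

\begin{theorem}[\cite{Gabrielov}, see also \cite{BCR}]\label{thm:gabrielov}
Let $(\C^k,0)\to(Z,o)$ be a holomorphic germ into a reduced and irreducible analytic
germ, with generic rank equal to $\dim Z$. If the pull-back of
$f\in\widehat\OO_{Z,o}$ is convergent, then $f\in\OO_{Z,o}$.
\end{theorem}

\begin{proposition}\label{prop:linear}
Suppose that $|\mu|=1$ and that $\mu$ is not a root of unity. Then there are positive
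integers $k_1,\dots,k_N$ and an affine surface $Y\subseteq\C^N$, invariant under the
action of $\C^*$ with these weights, together with an isomorphism $(Z,o)\simeq(Y,0)$
under which $\varphi$ becomes $\diag(\mu^{k_1},\dots,\mu^{k_N})$. The surface $Y$ is
smooth outside the origin and lies in no coordinate hyperplane.
\end{proposition}

\begin{proof}
The number $\mu$ is algebraic, so the theory of linear forms in logarithms gives
constants $c,M>0$ with $|\mu^k-1|\geq ck^{-M}$ for all $k\geq1$
\cite[Theorem 3.1]{Baker}. The small divisors of $\varphi$ at the cusp are
$\mu^{2i+3j}-\mu^2$ and $\mu^{2i+3j}-\mu^3$ with $i+j\geq2$. As $2i+3j\geq4$, they are
bounded below by a constant times a negative power of $i+j$. By Siegel's theorem
\cite{Zehnder} there are coordinates at the cusp in which
$$\varphi(x,y)=(\mu^2x,\mu^3y).$$
Let $\OO=\OO_{Z,o}$, with maximal ideal $\m$. The contraction induces an injective and
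$\varphi$-equivariant local homomorphism $\iota:\OO\to\C\{x,y\}$ of generic rank two.

The finite-dimensional spaces $\m/\m^j$ split into generalized eigenspaces of
$\varphi^*$, and the projections between them are surjective on each of these. We can
thus lift a basis of $\m/\m^2$ consisting of generalized eigenvectors, with eigenvalues
$\nu_1,\dots,\nu_N$, to elements $f_1,\dots,f_N\in\widehat\OO$ which are generalized
eigenvectors modulo every power of $\m$. The pull-back of $f_l$ can only involve
monomials $x^iy^j$ with $\mu^{2i+3j}=\nu_l$. Since $\mu$ is not a root of unity, this
pull-back is a polynomial, homogeneous for the weights $(2,3)$. Theorem
\ref{thm:gabrielov} now shows that $f_l\in\OO$. As $\iota$ is injective, $\iota(f_l)$ is
nonzero, of some weighted degree $k_l>0$, and $\varphi^*f_l=\mu^{k_l}f_l$.

The functions $f_l$ generate $\m$, so they embed $(Z,o)$ in $(\C^N,0)$. The ideal of the
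image is the kernel of the substitution $z_l\mapsto\iota(f_l)$. It contains the weighted
homogeneous components of each of its elements, and hence is generated by weighted
homogeneous polynomials. These define $Y$. Every point of $Y$ can be moved close to the
origin by $\C^*$, so $Y\setminus\{0\}$ is smooth.
\end{proof}

\section{Fillings and normal structures}

\subsection{Adding an invariant divisor}
Fix real numbers $\alpha_1,\dots,\alpha_N>0$ and consider the linear flow
$$R_u=\diag(e^{2\pi i\alpha_1u},\dots,e^{2\pi i\alpha_Nu}),\qquad u\in\C.$$
For $z\in\C^N\setminus\{0\}$ let $\ell(z)$ be the unique $s\in\R$ with $|R_{is}z|=1$. The
function $\ell$ is smooth and proper, tends to $-\infty$ at the origin, and satisfies
$$\ell(R_uz)=\ell(z)-\Im u.$$
Let $Y\subseteq\C^N$ be an affine surface invariant under this flow such that
$Y^*=Y\setminus\{0\}$ is smooth and connected. Its link $L=Y\cap\{\ell=0\}$ is a closed
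connected three-manifold. We will use the local model
$$U=\{(z,u)\in Y^*\times\C:\ \ell(z)<2\}\big/\,(z,u)\sim(R_1z,u+1),$$
which is the suspension of $R_1$. On it, $\ell=\ell(z)$ is a $\C$-invariant function.

\begin{definition}
A \emph{conical end} of a complex cylinder $X_0$ is a $\C$-equivariant holomorphic open
embedding $U\subseteq X_0$ such that $\{\ell\leq1\}$ is closed in $X_0$, and the image
$K$ of $X_0\setminus\{\ell<0\}$ in the base is compact.
\end{definition}

The maps $R_{is}$ commute with $R_1$ and shrink $\{\ell<2\}$ into any given neighborhood
of the origin. So only the germ of $Y$ at the origin matters when looking for a conical
end.

\begin{proposition}\label{prop:filling}
Let $X_0$ be a complex cylinder with a conical end. Then there is a complex cylinder $X$
with an invariant smooth divisor $\Sigma\simeq Y^*$ such that $X\setminus\Sigma$ is
equivariantly biholomorphic to $X_0$. The base of $X$ is the closed manifold
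$$K\cup(L\times D^2),$$
where $(y,e^{2\pi it})\in L\times\partial D^2$ is attached to the point
$[R_ty,t]\in\partial K$.
\end{proposition}

\begin{proof}
The functions
\begin{equation}\label{eq:coordinates}
y=R_{-u}z,\qquad q=e^{2\pi iu}
\end{equation}
are well defined on $U$, and $\ell(z)=\ell(y)+\frac1{2\pi}\log|q|$. They identify $U$
with the complement of $\Sigma=\{q=0\}$ in
$$X_1=\big\{(y,q)\in Y^*\times\C:\ |q|<e^{2\pi(2-\ell(y))}\big\}.$$
The action of $\C$ extends to $X_1$ by $u\cdot(y,q)=(R_{-u}y,e^{2\pi iu}q)$, and
$h_1=\ell(y)$ is a height for it. We extend the invariant function $\ell=\ell(z)$ by the
value $-\infty$ on $\Sigma$.

Let $X$ be the union of $X_0$ and $X_1$ along $U$. A point of $X_0\setminus U$ and a
point of $\Sigma$ are separated by the open sets $X_0\setminus\{\ell\leq1\}$ and
$\{\ell<0\}\subseteq X_1$, so $X$ is Hausdorff. Let $h_0$ be the height of $X_0$, and let
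$\chi$ be a smooth function equal to $1$ on $[-\infty,0]$ and to $0$ on $[1,\infty)$. As
$\chi(\ell)$ is $\C$-invariant,
$$h=(1-\chi(\ell))\,h_0+\chi(\ell)\,h_1,$$
extended by $h_0$ outside $X_1$, is a height on $X$. Finally, the quotient of
$\{\ell\leq0\}$ by $i\R$ is represented by the slice
$\{\ell(y)=0,\ |q|\leq1\}=L\times D^2$, and the attaching map is read off from
\eqref{eq:coordinates}.
\end{proof}

\begin{remark}
The suspension depends only on $R_1$, whereas the filling depends on its logarithm
$(\alpha_1,\dots,\alpha_N)$. This freedom is what will allow us to prescribe the first
Chern class. Note also that $h_1$ is a height because the $\alpha_j$ are real, which is
why we required $|\mu|=1$.
\end{remark}

\subsection{Rational homology spheres}

\begin{definition}
A \emph{linear tube} in a three-dimensional complex cylinder is an invariant open subset
which is equivariantly biholomorphic to
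$$(B\times\C)\big/\,(z,u)\sim(Gz,u+T),$$
where $B\subseteq\C^2$ is a ball centered at the origin, $T>0$, and $G\neq\id$ is a
diagonal unitary matrix. Its \emph{core} is the orbit $\{z=0\}$.
\end{definition}

\begin{proposition}\label{prop:spheres}
For every finite abelian group $A$ there is a complex cylinder whose base $V$ is a closed
simply connected five-manifold with $H_2(V)\simeq A\oplus A$, and which contains
arbitrarily many pairwise disjoint linear tubes.
\end{proposition}

\begin{proof}
Let $\gamma\in W_n$ and $\mu$ be given by Proposition \ref{prop:weyl}, let
$(S,C,\varphi)$ be given by Theorem \ref{thm:mcmullen}, and let $Y$ be given by
Proposition \ref{prop:linear}. Since $Y$ is normal, $Y^*$ is connected. Write
$\mu=e^{2\pi i\theta}$ with $\theta>0$ irrational, and put $\alpha_j=k_j\theta$, so that
$\varphi=R_1$ near the origin. We identify $Y^*\cap\{\ell<2\}$ with the complement of $C$
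in an invariant neighborhood, and set
$$F=S\setminus\big(C\cup\{\ell<0\}\big).$$
This is a compact $\varphi$-invariant manifold with boundary $L$. The suspension $X_0$ of
$\varphi$ on $S\setminus C$ has a conical end, for which $K$ is the mapping torus of
$\varphi|_F$. Let $X$ be the cylinder given by Proposition \ref{prop:filling}, and let
$V$ be its base.

We begin with the topology of $F$, which is a deformation retract of $S\setminus C$. As
$S$ is simply connected and $C$ is irreducible, $\pi_1(S\setminus C)$ is normally
generated by a meridian of $C$. The exceptional curve $E_1$ meets $C$ transversally at
one point, so this meridian is null-homotopic and $\pi_1(F)=1$. The curve $C$ is
homeomorphic to $S^2$ and has class $\kappa$, and $S/C$ is the union of $F$ and a cone
over $\partial F$. Hence, using duality for the first group,
$$H_2(F)\simeq H^2(S,C)\simeq\Lambda_n,\qquad
H_2(F,\partial F)\simeq H_2(S,C)\simeq I_n/\Z\kappa,\qquad H_1(F,\partial F)=0.$$
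The natural map $j:H_2(F)\to H_2(F,\partial F)$ is induced by the inclusion
$\Lambda_n\subseteq I_n$. It is injective because $\kappa^2\neq0$.

Extend the isotopy $R_t$, $0\leq t\leq1$, of $\partial F$ to an isotopy $\widetilde R_t$
of $F$ starting at the identity, and put $\psi=\widetilde R_1^{-1}\circ\varphi$. This map
is the identity on $\partial F$. The map $(x,t)\mapsto[\widetilde R_tx,t]$ identifies the
mapping torus of $\psi$ with $K$, and by Proposition \ref{prop:filling} it exhibits $V$
as the open book with page $F$ and monodromy $\psi$. The group $\pi_1(K)=\Z$ is generated
by a circle $\{y\}\times\partial D^2$, so $\pi_1(V)=1$ by van Kampen's theorem.

Collapsing a page of the open book gives
$H_k(V,F)\simeq H_k\big(F\times[0,1],\partial(F\times[0,1])\big)\simeq
H_{k-1}(F,\partial F)$. The exact sequence of the pair $(V,F)$ becomes
$$H_2(F,\partial F)\xrightarrow{\ \var\ }H_2(F)\longrightarrow H_2(V)
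\longrightarrow H_1(F,\partial F)=0,$$
where $\var$ sends a relative cycle $c$ to $\psi(c)-c$. On $H_2(F,\partial F)$ we have
$j\circ\var=\psi_*-1=\varphi_*-1$. As $j$ is injective, $\var$ sends the class of
$x\in I_n$ to $(\gamma-1)x$. Therefore $H_2(V)\simeq H(\gamma)\simeq A\oplus A$.

It remains to find the tubes. Let $k=\gcd(k_1,\dots,k_N)$ and $T=1/(k\theta)$. Through
$R_u$, the group $\C/T\Z$ acts properly on $Y^*$, and it acts freely on the nonempty open
set where no coordinate vanishes. Choose a small holomorphic slice
$\sigma:\Delta\to Y^*$ in this set, so that $(z_1,u)\mapsto R_{-u}\sigma(z_1)$ is an open
embedding of $\Delta\times\C/T\Z$. For small $z_2$, the map
$$(z_1,z_2,u)\longmapsto\big(R_{-u}\sigma(z_1),\,e^{2\pi iu}z_2\big)\in X_1$$
induces an equivariant open embedding of the quotient by
$(z,u)\sim(Gz,u+T)$, where $G=\diag(1,e^{-2\pi iT})$. Since $T$ is irrational,
$G\neq\id$. Small disjoint balls centered at points of $\Delta\times\{0\}$ give the
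desired tubes.
\end{proof}

\begin{example}
Let $\gamma=s_{a_0}\cdots s_{a_9}$ be the Coxeter element of $W_{10}$, the main example
of \cite{McMullen}. Its characteristic polynomial on $\Lambda_{10}$ is Lehmer's
polynomial, which is irreducible, so $\gamma$ already satisfies the conclusion of
Proposition \ref{prop:weyl} with $A=0$. We obtain a normal almost contact structure on
$S^5$ whose vector field $\xi$ restricts, away from the binding, to the suspension of
McMullen's automorphism.
\end{example}

\subsection{From rational homology spheres to the general case}

\begin{proposition}\label{prop:surgery}
Let $X$ be a complex cylinder with $c_1(X)=0$, whose base $V$ is a closed simply
connected five-manifold, and fix a linear tube in $X$. For every integer $d\geq0$ there
is a complex cylinder $X'$ with closed simply connected base $V'$ such that
\begin{enumerate}
\item $H_2(V')\simeq H_2(V)\oplus\Z$,
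\item $c_1(X')$ has divisibility $d$, and
\item up to rescaling, the complement of the core in $X$ embeds equivariantly in $X'$.
\end{enumerate}
\end{proposition}

\begin{proof}
After rescaling we may assume that $T=1$. Choose $\alpha_1,\alpha_2>0$ with
$G=\diag(e^{2\pi i\alpha_1},e^{2\pi i\alpha_2})$. The complement of the core then has a
conical end with $Y=\C^2$, and we let $X'$ be its filling. The attaching map of
Proposition \ref{prop:filling} extends linearly from $S^3\times\partial D^2$ to a tubular
neighborhood of the circle that the core defines in $V$. So $V'$ is obtained from $V$ by
surgery on a framed circle. This circle is null-homotopic, hence isotopic into a ball,
and $V'$ is the connected sum of $V$ with an $S^3$-bundle over $S^2$. The image
$S^3\times\{0\}$ of $\Sigma$ is a fiber of this bundle. It meets a section once, so its
dual class $[\Sigma]\in H^2(V')$ is primitive. It only remains to arrange (2).

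Let $\Omega$ be a nowhere vanishing continuous section of the canonical bundle of $X$. On
the tube we write $\Omega=f(z,u)\,dz_1\wedge dz_2\wedge du$, where
$f(Gz,u+1)\det G=f(z,u)$. Let $2\pi\beta$ be the variation of the argument of $f(0,u)$ as
$u$ goes from $0$ to $1$. By \eqref{eq:coordinates}, the form
$$dy_1\wedge dy_2\wedge dq
=2\pi i\,e^{2\pi i(1-\alpha_1-\alpha_2)u}\,dz_1\wedge dz_2\wedge du$$
generates the canonical bundle of $X'$ near $\Sigma$. A meridian $t\mapsto(R_ty,t)$ of
$\Sigma$ is homotopic in the tube to the loop $t\mapsto(0,t)$. Along it, the quotient of
$\Omega$ by this generator therefore has winding number
$$m=\beta+\alpha_1+\alpha_2-1\in\Z.$$
Since $\Omega$ trivializes the canonical bundle outside the connected divisor $\Sigma$,
we get $c_1(X')=-m[\Sigma]$.

We could also have rescaled by $-1$ before performing the construction. This replaces
$G$ by $G^{-1}$ and $\beta$ by $-\beta$, and leads to
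$$m'=-\beta+\alpha_1'+\alpha_2'-1,$$
where $\alpha_j'>0$ and $\alpha_j'\equiv-\alpha_j\pmod\Z$. Take all four exponents in
$(0,1]$. Then $\alpha_j+\alpha_j'$ equals $2$ if the corresponding entry of $G$ is $1$,
and equals $1$ otherwise. Since $G\neq\id$, we obtain $m+m'\leq1$. So one of these two
integers is at most $0$, and by symmetry we may assume that $m\leq0$. Replacing
$\alpha_1$ by $\alpha_1+d-m$ gives $c_1(X')=-d[\Sigma]$, as we wanted.
\end{proof}

\begin{theorem}\label{thm:main}
Every almost contact structure on a closed simply connected five-manifold is homotopic to
a normal one.
\end{theorem}

\begin{proof}
Let $\sigma$ be such a structure on $V$. By Proposition \ref{prop:barden} we can write
$H_2(V)\simeq A\oplus A\oplus\Z^r$ with $A$ finite. Let $d$ be the divisibility of
$c_1(\sigma)$, which is $0$ if $r=0$.

Proposition \ref{prop:spheres} provides a complex cylinder with $r$ disjoint linear
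tubes, whose base is closed and simply connected and has $H_2\simeq A\oplus A$. Its first
Chern class vanishes because $H^2=0$. We apply Proposition \ref{prop:surgery} to the
tubes one after the other, with divisibility $0$ at every step but the last, where we use
$d$. By item (3) of that proposition, the tubes not yet used remain linear tubes. The
base $V'$ of the final cylinder is closed and simply connected, and
$H_2(V')\simeq H_2(V)$. By Lemma \ref{lem:cylinder} it has a normal structure $\sigma'$
whose first Chern class has divisibility $d$. Proposition \ref{prop:barden} gives a
diffeomorphism $f:V\to V'$ such that the normal structure $f^*\sigma'$ is homotopic to
$\sigma$.
\end{proof}

\begin{corollary}\label{cor:yau}
For a closed simply connected five-manifold $V$, the following are equivalent:
\begin{enumerate}
\item $w_2(V)$ is the reduction of an integral class,
\item $V$ has a normal almost contact structure,
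\item $V$ has a transversely holomorphic foliation by real curves,
\item $V\times S^1$ has a complex structure.
\end{enumerate}
If they hold, then every almost complex structure on $V\times S^1$ is homotopic to a
complex structure. Moreover, $V\times V'$ is complex whenever $V'$ is an odd-dimensional
sphere or another closed simply connected five-manifold satisfying these conditions.
\end{corollary}

\begin{proof}
Each of (2), (3) and (4) gives a complex structure on the bundle $TV\oplus\R$, and hence
implies (1). Conversely, (1) implies that $V$ is almost contact \cite{Geiges91}, so by
the proof of Theorem \ref{thm:main} it is the base of a complex cylinder $X$. This gives
(2), and the quotient $X/i\Z$ gives (4). The $\C$-orbits form a holomorphic foliation of
$X$ transverse to $h^{-1}(0)$, which gives (3). The claim about products follows from
Examples \ref{ex:sphere} and \ref{ex:product}.

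Finally, let $J$ be an almost complex structure on $V\times S^1$. After a homotopy it is
orthogonal for a product metric, and then it induces an almost contact structure on
$V\times\{1\}$. A homotopic normal structure defines a complex structure $J'$ on
$V\times S^1$ with the same orientation as $J$. The restriction
$H^2(V\times S^1)\to H^2(V)$ is an isomorphism of torsion-free groups, so
$c_1(J)=c_1(J')$ and the two structures are homotopic.
\end{proof}

\begin{example}
Suppose that a closed simply connected five-manifold $V$ has a circle action without
fixed points. By \cite{Kollar}, for each prime $p$ there are at most $b_2(V)+1$ exponents
$i$ such that $\Z/p^i$ is a summand of $H_2(V)$. Now apply Proposition
\ref{prop:spheres} to $A=\Z/3\oplus\Z/9$. The resulting manifold is normal, and its
product with a circle is complex, although it has no such circle action. In fact it has
no nowhere vanishing Killing field for any metric, since the closure of the flow of such
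a field would be a torus containing a circle without fixed points. In particular it is
neither Sasakian nor a Seifert bundle, so non-isometric flows cannot be avoided in
Theorem \ref{thm:main}.
\end{example}

Our argument relies on the simple connectivity of the page and on the Smale--Barden
classification, and it says nothing about general fundamental groups. To use it in
higher dimensions, one would need a supply of automorphisms acting on the middle homology
as freely as the Weyl groups do for rational surfaces. We leave both questions open.

\end{document}
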